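\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Analytic finite energy Euler flows]{Analytic finite energy solutions to the stationary Euler equations without stagnation points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct stationary solutions of the incompressible Euler equations in $\R^3$ which are real analytic, decay exponentially with all their derivatives, and vanish nowhere. In particular, the theorem of De Regibus, Esposito and Ruiz that a planar flow of finite energy has a stagnation point does not extend to three dimensions. The construction works in every odd dimension $N\ge3$ and depends on two free functions of one variable. In $\R^3$ we also obtain flows whose vorticity never vanishes and whose invariant tori foliate the complement of a line and a circle.
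\end{abstract}

\maketitle

\section{Introduction}

We consider the stationary Euler equations in the whole space,
\begin{equation}\label{Eu}\tag{E}
\begin{cases}
v\cdot\nabla v=-\nabla p&\text{in }\R^N,\\
\divv v=0&\text{in }\R^N,
\end{cases}
\end{equation}
and look for solutions of \emph{finite energy}, meaning that $v\in L^2(\R^N)$. The Bernoulli function and the stagnation set of a solution are
\[
B=\tfrac12|v|^2+p,\qquad \mathbf S=\{x\in\R^N: v(x)=0\}.
\]
The function $B$ is constant along streamlines. For $N=3$ we write $\omega=\curl v$, and the first equation in \eqref{Eu} becomes $v\times\omega=\nabla B$.

In the plane the stagnation set largely determines the flow. Hamel and Nadirashvili \cite{HN19} showed that a flow whose speed lies between two positive constants is a shear flow. The finite energy case was taken up by De Regibus, Esposito and Ruiz \cite{DER25}. They proved that $\mathbf S$ is never empty, and that the flow is circular if $\mathbf S$ is connected and the vorticity does not oscillate at infinity. See \cite{ASV26,FWXZ26} for later results in exterior domains and for vorticities of one sign. Analytic planar flows of finite energy are plentiful, the simplest being the circular ones.

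In three dimensions it is not obvious that there is any solution of finite energy. There is no nontrivial one among Beltrami fields \cite{Nad14,CC15}, nor among axisymmetric flows without swirl \cite{JX09}. The classical vortex rings \cite{FB74,Ni80,Tur89,Abe22} travel, so in the frame in which they are stationary they tend to a nonzero constant. Gavrilov \cite{Gav19} found smooth solutions with compact support; see also Constantin, La and Vicol \cite{CLV19}. These flows are \emph{localizable}: the pressure is constant along streamlines, and this allows one to cut off a solution defined near a circle. Compactly supported flows that are not localizable, but have limited regularity, were given by Prendergast \cite{Pre56} and by Dom\'inguez-V\'azquez, Enciso and Peralta-Salas \cite{DEP21}.

All these examples of finite energy are at rest outside a bounded set. This leaves two questions. Can a three-dimensional flow of finite energy be real analytic? Must it have a stagnation point, as in the plane? We answer both.

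Let $N=2n+1\geq 3$ and $m=N-2$. Write $x=(y,z)\in\R^{2n}\times\R$ and $r=|y|$, and let $J$ be multiplication by $i$ in $\R^{2n}=\mathbb C^n$. With $e_r=y/r$ and $e_\theta=Je_r$, our flows have the form
\begin{equation}\label{ansatz}
v=-\frac{\psi_z}{r^m}\,e_r+\frac{\psi_r}{r^m}\,e_z+\frac{C(\psi)}{r}\,e_\theta,
\qquad p=H(\psi)-\frac12|v|^2,
\end{equation}
for a stream function $\psi=\psi(r,z)$. For $N=3$ this is an axisymmetric flow with swirl. We shall prescribe $H$, and prescribe $C$ up to a constant factor. Let $H,K\in\mathcal C^\infty([0,\infty))$ satisfy, for some $A\ge1$,
\begin{equation}\label{P}\tag{P}
\begin{gathered}
H(0)=K(0)=K'(0)=0,\\
t\le H'(t)\le At\quad\text{and}\quad 0<K'(t)\le A\qquad\text{for all }t>0 .
\end{gathered}
\end{equation}
An analytic pair with these properties is
\begin{equation}\label{model}
H(t)=\frac{t^2}{2},\qquad K(t)=\frac{t^2}{\sqrt{1+t^2}}.
\end{equation}

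\begin{theorem}\label{thm1}
Let $N\ge3$ be odd and let $H,K$ satisfy \eqref{P}. There exists a smooth solution $(v,p)$ of \eqref{Eu} such that:
\begin{enumerate}[label=(A\arabic*)]
\item $v$ has no stagnation points;
\item there is $\delta>0$ such that, for every $k\ge0$ and some constant $C_k$,
\[
|D^kv(x)|+|D^kp(x)|\le C_k\,e^{-\delta|x|}\qquad\text{in }\R^N;
\]
\item for $r>0$, $(v,p)$ is given by \eqref{ansatz} with $\psi>0$ and $C=\lambda K$ for some $\lambda>0$;
\item if $H$ and $K$ are real analytic on $[0,\infty)$, then $v$ and $p$ are real analytic in $\R^N$.
\end{enumerate}
\end{theorem}

To the best of our knowledge, these are the first nontrivial analytic solutions of finite energy in $\R^3$, or in any odd dimension. They also appear to be the first solutions of finite energy with $\mathbf S=\emptyset$. They are not localizable: the axis $\{r=0\}$ is a streamline along which the pressure is negative and tends to zero.

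In three dimensions we can describe all the streamlines for a suitable choice of $C$.

\begin{theorem}\label{thm2}
There exists a real analytic, axisymmetric solution of \eqref{Eu} in $\R^3$ which satisfies \emph{(A1)}, \emph{(A2)} and the following:
\begin{enumerate}[label=\roman*)]
\item $B$ vanishes exactly on the axis and attains its maximum exactly on a circle. At every other point $\nabla B\ne0$, and the other level sets of $B$ are nested invariant tori.
\item The vorticity $\omega$ vanishes nowhere.
\item In all but countably many of the tori every streamline is dense. The remaining tori consist of closed streamlines, among which there are infinitely many knot types.
\end{enumerate}
\end{theorem}

Thus the invariant tori are arranged as in the Hopf fibration. The theorem can also be read in magnetohydrostatics. With $P=P_\infty-B$ we have $\curl v\times v=\nabla P$. Hence $v$ is the magnetic field of an analytic plasma equilibrium with nested flux surfaces, confined only by the ambient pressure $P_\infty$. Localized equilibria of this kind have been observed numerically by Gruzinov \cite{Gru10} and by Smiet et al.\ \cite{Smi15}. The closest exact solutions that we know are those of Bogoyavlenskij \cite{Bog00}. They are analytic and decay in $r$, but they do not decay in $z$ and have infinite energy.

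Two things are not settled here. All our flows are rotationally symmetric. Moreover, we do not know whether finite energy forces a stagnation point in even dimensions $N\ge4$, where the elementary solution $v=e^{-|x|^2}Jx$ has exactly one.

Let us explain the proofs. For $N=3$ and $H(t)=t^2/2$, the stream function has to solve the Grad--Shafranov equation
\[
-\psi_{rr}+\frac{\psi_r}{r}-\psi_{zz}+r^2\psi=C(\psi)C'(\psi).
\]
In the theory of vortex rings the Bernoulli term drives the flow, and localization comes from the stream at infinity. Here the Bernoulli term has the opposite sign and acts as a harmonic trap. The linear operator then has a spectral gap, and the swirl term is a focusing nonlinearity. So the equation has solitary waves in the variable $z$, with no stream at infinity. Their positivity excludes stagnation: the swirl is nonzero off the axis, and the axial velocity is nonzero on it. For Theorem~\ref{thm2} we work close to the edge of the gap, where the solution is locally close to a multiple of the mode $r^2e^{-r^2/2}$ of \cite{Bog00}.

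Once the problem is posed in this way, the tools are classical. We use constrained maximization with Steiner symmetrization, as in Fraenkel and Berger \cite{FB74}. We remove the singularity on the axis by Ni's device of raising the dimension by two \cite{Ni80}, and we obtain the decay by Agmon's weighted estimates \cite{Agm82}.

Section~\ref{sec:red} reduces \eqref{Eu} to a semilinear equation and sets up the function space. This equation is solved in Section~\ref{sec:pde}. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections~\ref{sec:thm1} and~\ref{sec:thm2}.

\subsection*{Notation} We put $\Pi=\{(r,z):r>0\}$. Integrals with no domain indicated are taken over $\Pi$ with respect to $dr\,dz$, and $\nabla$, $\divv$ act in the variables $(r,z)$ when applied to functions on $\Pi$. We extend $H$ and $K$ to $\R$ as even functions. The letter $M$ denotes constants that may change from line to line.

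\section{Reduction to a semilinear equation}\label{sec:red}

For $N=3$ the next lemma is the usual derivation of the Grad--Shafranov equation.

\begin{lemma}\label{lem:GS}
Let $H$ and $C$ be smooth, and let $\psi$ be a smooth solution of
\begin{equation}\label{GS}
-\divv\left(r^{-m}\nabla\psi\right)+r^mH'(\psi)=r^{m-2}C(\psi)C'(\psi)\qquad\text{in }\Pi.
\end{equation}
Then \eqref{ansatz} solves \eqref{Eu} in $\{r>0\}$.
\end{lemma}

\begin{proof}
Write $v=a\,e_r+b\,e_z+d\,e_\theta$. Since $\divv e_r=m/r$ and $\divv e_\theta=0$, we have
\[
\divv v=r^{-m}(r^ma)_r+b_z=0.
\]
The fields $e_r$ and $e_\theta$ are constant in the directions $e_r$ and $e_z$, while $(e_\theta\cdot\nabla)e_r=e_\theta/r$ and $(e_\theta\cdot\nabla)e_\theta=-e_r/r$. With $D=a\,\partial_r+b\,\partial_z$, this gives
\[
v\cdot\nabla v=\Big(Da-\frac{d^2}{r}\Big)e_r+(Db)\,e_z+\frac{D(rd)}{r}\,e_\theta .
\]
The last term vanishes because $rd=C(\psi)$ and $D\psi=0$. Put $\zeta=b_r-a_z=\divv(r^{-m}\nabla\psi)$. Then
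\[
(Da,Db)=\nabla\frac{a^2+b^2}{2}-\frac{\zeta}{r^m}\nabla\psi,
\qquad
\Big(-\frac{d^2}{r},0\Big)=\nabla\frac{d^2}{2}-\frac{CC'(\psi)}{r^2}\nabla\psi .
\]
Adding these identities and using \eqref{GS}, we obtain
\[
v\cdot\nabla v=\tfrac12\nabla|v|^2-H'(\psi)\nabla\psi=-\nabla p. \qedhere
\]
\end{proof}

Let $\X$ be the completion of $\mathcal C_c^\infty(\Pi)$ for the Hilbert norm
\[
\|\psi\|^2=\int\left(r^{-m}|\nabla\psi|^2+r^m\psi^2\right).
\]

\begin{lemma}\label{lem:ineq}
For every $\psi\in\X$:
\begin{align}
&\int r^k\psi^2\le\|\psi\|^2 &&\text{if }-m-2\le k\le m,\label{hardy}\\
&\int_{\{r<\e\}\cup\{r>1/\e\}} r^{m-2}\psi^2\le\e^2\|\psi\|^2&&\text{if }0<\e<1,\label{tails}\\
&\int_\R\psi(r,z)^2\,dz\le\|\psi\|^2&&\text{for a.e. }r>0.\label{slice}
\end{align}
If $m=1$, then moreover
\begin{equation}\label{gap}
\|\psi\|^2=4\int\frac{\psi^2}{r}+\int\frac{\psi_z^2}{r}+\int\frac1r\Big(\psi_r-\Big(\frac2r-r\Big)\psi\Big)^2 .
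\end{equation}
\end{lemma}

\begin{proof}
By density we may take $\psi\in\mathcal C_c^\infty(\Pi)$. An integration by parts gives
\[
\int r^{-m-2}\psi^2=\frac{2}{m+1}\int r^{-m-1}\psi\psi_r .
\]
As $m\ge1$, the Cauchy--Schwarz inequality yields $\int r^{-m-2}\psi^2\le\int r^{-m}\psi_r^2$. Therefore
\[
\int(r^{-m-2}+r^m)\psi^2\le\|\psi\|^2 .
\]
This implies \eqref{hardy}. It also implies \eqref{tails}, because $r^{m-2}\le\e^{2}r^{-m-2}$ for $r<\e$ and $r^{m-2}\le\e^2r^m$ for $r>1/\e$.

The left hand side of \eqref{slice} is at most $2\int|\psi\psi_r|\le\|\psi\|^2$. Finally, \eqref{gap} follows by expanding the square and using
\[
-\int\Big(\frac{2}{r^2}-1\Big)(\psi^2)_r=-4\int\frac{\psi^2}{r^3}. \qedhere
\]
\end{proof}

\section{Solitary waves for the semilinear equation}\label{sec:pde}

Throughout this section $H$ and $K$ satisfy \eqref{P}. To cover both theorems we introduce a parameter $\mu$, with
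\[
\mu\in[0,4)\ \text{ if }N=3,\qquad\qquad \mu=0\ \text{ if }N\ge5 .
\]
Set $\kappa=1-\mu/4$. By \eqref{gap},
\begin{equation}\label{coercive}
Q(\psi):=\|\psi\|^2-\mu\int r^{m-2}\psi^2\ \ge\ \kappa\|\psi\|^2 .
\end{equation}
Define
\[
\E(\psi)=Q(\psi)+\int r^m\big(2H(\psi)-\psi^2\big),\qquad
\G(\psi)=\int r^{m-2}K(\psi)^2 .
\]
By \eqref{P} we have $2H(t)\ge t^2$, $|H'(t)|\le A|t|$ and $|KK'(t)|\le A^2|t|$. Together with \eqref{hardy}, this shows that $\E$ and $\G$ are of class $\mathcal C^1$ on $\X$ and that $\E\ge Q$. For $\psi\ne0$ it also gives
\begin{equation}\label{radial}
\E'(\psi)\psi\ge2Q(\psi)>0,\qquad \G'(\psi)\psi>0 .
\end{equation}

\begin{proposition}\label{prop:max}
For every $E>0$ the functional $\G$ attains its maximum over $\{\E\le E\}$ at a function $\psi\ge0$, $\psi\neq 0$, which is even in $z$ and nonincreasing in $|z|$. Moreover, $\E(\psi)=E$, and there is $\Lambda>0$ such that
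\begin{equation}\label{EL}
\int\left(r^{-m}\nabla\psi\cdot\nabla\eta+r^mH'(\psi)\eta\right)
=\int r^{m-2}\big(\mu\psi+\Lambda KK'(\psi)\big)\eta
\end{equation}
for all $\eta\in\X$.
\end{proposition}

\begin{proof}
The set $\{\E\le E\}$ is bounded by \eqref{coercive}, so the supremum $S$ of $\G$ on it is finite. Clearly $S>0$.

\medskip
\noindent{\bf Step 1. A symmetric maximizing sequence.}
\medskip

By \eqref{radial}, $\E(s\psi)$ is strictly increasing in $s>0$ when $\psi\ne0$. Hence the functions of $\mathcal C_c^\infty(\Pi)$ with $\E<E$ are dense in $\{\E\le E\}$, and we may choose a maximizing sequence among them. Replace each term by the Steiner symmetrization of its absolute value in the variable $z$, and call the result $\psi_j$. This is a Lipschitz function with compact support in $\Pi$.

The operation preserves every integral of an even function of $\psi$ against a weight depending on $r$. For a.e.\ $r$ it does not increase $\int_\R\psi_z^2\,dz$, by the one-dimensional P\'olya--Szeg\H o inequality. It does not increase $\int_\R\psi_r^2\,dz$ either, as one sees by applying the $L^2(\R)$ contraction property of rearrangement to difference quotients in $r$. Thus $\E(\psi_j)\le E$ and $\G(\psi_j)\to S$.

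Passing to a subsequence, $\psi_j\to\psi$ weakly in $\X$, in $L^2_{\rm loc}(\Pi)$ and a.e. The limit is nonnegative, even in $z$ and nonincreasing in $|z|$. The positive quadratic form $Q$ is weakly lower semicontinuous, and Fatou's lemma applies to the other term of $\E$. Hence $\E(\psi)\le E$.

\medskip
\noindent{\bf Step 2. The limit is a maximizer.}
\medskip

Fix $\e\in(0,1)$ and $L>0$. Since $|K(t)|\le A|t|$, inequality \eqref{tails} shows that the region $\{r<\e\}\cup\{r>1/\e\}$ contributes at most $M\e^2$ to $\G(\psi_j)$.

Next, $K(t)=O(t^2)$ at $0$ and $K(t)=O(t)$ at infinity, so $K(t)^2\le Mt^3$ for $t\ge0$. By monotonicity in $|z|$ and \eqref{slice}, we have $2L\,\psi_j(r,L)^2\le M$. Hence
\[
\int_{|z|>L}K(\psi_j)^2\,dz\le M\,\psi_j(r,L)\int_\R\psi_j^2\,dz\le ML^{-1/2}.
\]
On the rectangle $[\e,1/\e]\times[-L,L]$ we have $K(\psi_j)\to K(\psi)$ in $L^2$. Altogether,
\[
S\le\G(\psi)+M\e^2+M_\e L^{-1/2}.
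\]
Letting $L\to\infty$ and then $\e\to0$, we find $\G(\psi)=S$. In particular $\psi\ne0$.

\medskip
\noindent{\bf Step 3. The equation.}
\medskip

Since $\G'(\psi)\psi>0$, the constraint is active: $\E(\psi)=E$. By \eqref{radial} and the Lagrange multiplier rule, $\E'(\psi)=\Lambda\G'(\psi)$ for some $\Lambda>0$. This is \eqref{EL}.
\end{proof}

To study $\psi$ near the axis, we define a function on $\R^{N+2}=\R^{m+3}\times\R$ by
\[
\phi(\xi,z)=\frac{\psi(r,z)}{r^{m+1}},\qquad r=|\xi|.
\]
We also introduce
\[
h(t)=\frac{H'(t)}{t}\in[1,A],\qquad
\gamma(t)=\mu+\Lambda\frac{KK'(t)}{t}\in[\mu,\mu+\Lambda A^2].
\]
Both functions are smooth on $[0,\infty)$, and $\gamma(0)=\mu$.

\begin{proposition}\label{prop:reg}
Let $\psi$ be given by Proposition~\ref{prop:max}. Then $\phi$ is smooth and positive in $\R^{N+2}$, and
\begin{equation}\label{lift}
-\Delta\phi+V\phi=0,\qquad V=r^{2m}h(r^{m+1}\phi)-r^{2m-2}\gamma(r^{m+1}\phi).
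\end{equation}
Moreover:
\begin{enumerate}[label=\roman*)]
\item if $H$ and $K$ are real analytic, so is $\phi$;
\item there is $\delta>0$ such that $|D^k\phi|\le C_ke^{-\delta|(\xi,z)|}$ for every $k\ge0$;
\item $\phi_z<0$ for $z>0$, and $\phi_{zz}<0$ for $z=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We proceed in three steps.

\medskip
\noindent{\bf Step 1. Regularity and positivity.}
\medskip

For functions related by $\psi=r^{m+1}\phi$ one has
\begin{gather*}
\divv(r^{-m}\nabla\psi)=r\Big(\phi_{rr}+\frac{m+2}{r}\phi_r+\phi_{zz}\Big)=r\,\Delta\phi,\\
r^{-m}|\nabla\psi|^2=r^{m+2}(\phi_r^2+\phi_z^2)+(m+1)(r^{m+1}\phi^2)_r .
\end{gather*}
By the second identity, for $\psi\in\mathcal C_c^\infty(\Pi)$,
\begin{equation}\label{iso}
\int_{\R^{N+2}}|\nabla\phi|^2=\sigma\int r^{-m}|\nabla\psi|^2,\qquad
\int_{\R^{N+2}}\phi^2=\sigma\int r^{-m}\psi^2,
\end{equation}
where $\sigma=|\mathbb S^{m+2}|$. By \eqref{hardy} and density, \eqref{iso} holds on $\X$, and our function $\phi$ belongs to $H^1(\R^{N+2})$.

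The first identity and \eqref{EL} give \eqref{lift} in $\{\xi\ne0\}$. The line $\{\xi=0\}$ has codimension at least $4$, hence zero capacity, and $V$ is locally bounded. So \eqref{lift} holds weakly in all of $\R^{N+2}$.

Linear theory \cite{GT} now gives $\phi\in\mathcal C^{1,\alpha}_{\rm loc}$, and $\phi>0$ by the strong maximum principle. Since $m$ is odd, the powers $r^{2m}$, $r^{2m-2}$ and $r^{m+1}$ are polynomials in $\xi$. Thus $V$ is a smooth function of $(\xi,\phi)$, and $\phi$ is smooth by Schauder estimates. If $H$ and $K$ are analytic, then $V$ is an analytic function of $(\xi,\phi)$. Smooth solutions of analytic elliptic equations are analytic \cite{Mor58}, and i) follows.

\medskip
\noindent{\bf Step 2. Decay.}
\medskip

The potential is bounded below, because $V\ge r^{2m}-(\mu+\Lambda A^2)r^{2m-2}$. So $-\Delta\phi\le M\phi$, and the local maximum principle gives
\begin{equation}\label{mean}
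\phi(X)\le M\|\phi\|_{L^2(B_1(X))}\qquad\text{for all }X\in\R^{N+2}.
\end{equation}
In particular $\phi\to0$ at infinity.

Fix $\delta>0$ with $3\delta^2\le\kappa/2$. Choose $R$ with $\Lambda A^2\le\delta^2R^2$. On $\{r\le R\}$ we have $\psi\to0$ uniformly as $|z|\to\infty$, and $KK'(t)/t\to0$ as $t\to0$. Hence there is $L$ such that
\begin{equation}\label{small}
\Lambda r^{m-2}\frac{KK'(\psi)}{\psi}\le\delta^2(r^{m-2}+r^m)
\qquad\text{outside }\{r\le R,\ |z|\le L\}.
\end{equation}

For $j\ge1$ let $\rho=\delta\min\{\sqrt{r^2+z^2},j\}$ and $u=e^\rho\psi$. By \eqref{hardy}, both $u$ and $e^{2\rho}\psi$ belong to $\X$. Take $\eta=e^{2\rho}\psi$ in \eqref{EL}, and use
\[
\nabla\psi\cdot\nabla(e^{2\rho}\psi)=|\nabla u|^2-|\nabla\rho|^2u^2,\qquad H'(\psi)\ge\psi .
\]
With \eqref{coercive}, \eqref{small} and \eqref{hardy} we obtain
\[
\kappa\|u\|^2\le Q(u)\le\delta^2\int\big(r^{-m}+r^{m-2}+r^m\big)u^2+M\le3\delta^2\|u\|^2+M,
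\]
where $M$ does not depend on $j$. Therefore $\|u\|$ is bounded independently of $j$. By \eqref{hardy}, \eqref{iso} and monotone convergence, $e^{\delta|X|}\phi\in L^2(\R^{N+2})$. Then \eqref{mean} gives $\phi\le Me^{-\delta|X|}$.

It follows that $\psi$ is bounded. Consequently every derivative of $V$ with respect to $(\xi,\phi)$, evaluated along the solution, grows at most polynomially. Interior estimates for \eqref{lift} on balls of fixed radius give, by induction on $k$,
\[
|D^k\phi(X)|\le M_k(1+|X|)^{M_k}e^{-\delta|X|}.
\]
This proves ii), with $\delta/2$ in place of $\delta$.

\medskip
\noindent{\bf Step 3. Monotonicity.}
\medskip

Differentiating \eqref{lift}, we see that $\phi_z$ solves a linear equation $\Delta w=W w$ with $W$ locally bounded. It is nonpositive for $z>0$ and vanishes for $z=0$. It is not identically zero, since $\phi$ is positive and decays. The strong maximum principle and Hopf's lemma give iii).
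\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec:thm1}

We carry out the construction for every admissible $\mu$, since the general case is needed in the next section. Theorem~\ref{thm1} is the case $\mu=0$.

Fix $E>0$, and let $\psi$, $\phi$ and $\Lambda$ be as in Section~\ref{sec:pde}. Define
\begin{equation}\label{defC}
C(t)=t\,c(t),\qquad c(t)=\sqrt{\mu+\Lambda\,\frac{K(t)^2}{t^2}} .
\end{equation}
If $\mu=0$, then $C=\sqrt\Lambda\,K$ and $c(t)=\sqrt\Lambda\,K(t)/t$. If $\mu>0$, the radicand is positive on $[0,\infty)$. In both cases $c$ is smooth on $[0,\infty)$, positive on $(0,\infty)$, and analytic when $K$ is. Moreover,
\[
CC'(t)=\mu t+\Lambda KK'(t).
\]
So \eqref{EL} says that $\psi$ solves \eqref{GS}. By Lemma~\ref{lem:GS}, formula \eqref{ansatz} solves \eqref{Eu} in $\{r>0\}$.

Now restrict $\phi$ to the subspace $\R^{m+1}\times\R=\R^N$ of $\R^{N+2}$. Since $\psi=r^{m+1}\phi$ and $m=2n-1$, formula \eqref{ansatz} becomes
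\begin{equation}\label{vphi}
\begin{gathered}
v=-\phi_z\,y+\big(2n\,\phi+y\cdot\nabla_y\phi\big)e_z+|y|^{2n-2}\phi\;c\big(|y|^{2n}\phi\big)\,Jy,\\
p=H\big(|y|^{2n}\phi\big)-\tfrac12|v|^2 .
\end{gathered}
\end{equation}
These expressions are smooth in all of $\R^N$, so by continuity \eqref{Eu} holds on the axis as well. Properties (A2) and (A4) follow from \eqref{vphi} and Proposition~\ref{prop:reg}, after decreasing $\delta$. Property (A3) holds with $\lambda=\sqrt\Lambda$ when $\mu=0$.

It remains to check (A1). Off the axis, $v\cdot e_\theta=C(\psi)/r>0$. On the axis, $v=2n\,\phi\,e_z\ne0$. \qed

\section{Proof of Theorem~\ref{thm2}}\label{sec:thm2}

Let $N=3$, so that $m=1$, and take $H,K$ as in \eqref{model}. Then $\E=Q$ and
\begin{equation}\label{Kid}
KK'(t)=t\Big(1-\frac{1}{(1+t^2)^2}\Big),\qquad t\,KK'(t)\ge K(t)^2 .
\end{equation}
Fix a nonzero $\chi\in\mathcal C_c^\infty(\R)$. For small $\e>0$ set
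\[
\mu=4-\e^2,\qquad w_\e(r,z)=r^2e^{-r^2/2}\chi(\e z),\qquad E=Q(w_\e).
\]
Let $\psi$, $\phi$, $\Lambda$ and $(v,p)$ be the objects constructed above for these values; they depend on $\e$. By Section~\ref{sec:thm1}, the flow is analytic and satisfies (A1) and (A2). We show that i)--iii) hold when $\e$ is small enough.

\medskip
\noindent{\bf Step 1. The equation is almost linear.}
\medskip

The last term of \eqref{gap} vanishes for $w_\e$. A change of variables then gives $E=c_1\e$ and $\G(w_\e)=c_2/\e$, with $c_1,c_2>0$ independent of $\e$. Take $\eta=\psi$ in \eqref{EL}, and use \eqref{Kid} and the maximality of $\psi$:
\[
c_1\e=Q(\psi)=\Lambda\int\frac{\psi\,KK'(\psi)}{r}\ge\Lambda\G(\psi)\ge\Lambda\G(w_\e)=\frac{\Lambda c_2}{\e}.
\]
Thus $\Lambda\le M\e^2$. By \eqref{Kid}, equation \eqref{lift} reads
\begin{equation}\label{almost}
-\Delta\phi+r^2\phi=\gamma(\psi)\,\phi\quad\text{in }\R^4\times\R,\qquad |\gamma(\psi)-4|\le M\e^2 .
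\end{equation}
From now on $\e$ is so small that $\gamma\le5$.

\medskip
\noindent{\bf Step 2. As $\e\to0$, the function $\hat\phi=\phi/\max\phi$ tends to $e^{-r^2/2}$ in $\mathcal C^1_{\rm loc}(\R^5)$ and in $\mathcal C^2_{\rm loc}(\{r>0\})$.}
\medskip

The maximum of $\phi$ is attained on $\{z=0\}$, and by \eqref{almost} at a point with $r^2\le5$. In $\{r>3\}$ we have $r^2-\gamma\ge4$ and $\Delta e^{-r}\le e^{-r}$, so $e^{3-r}$ is a supersolution of \eqref{almost} there. Since $\hat\phi\le1$ and $\hat\phi\to0$ at infinity, the maximum principle gives
\[
0<\hat\phi\le\min\{1,e^{3-r}\}.
\]
By interior estimates, every sequence $\e\to0$ has a subsequence along which $\hat\phi$ converges in $\mathcal C^1_{\rm loc}$. The limit $\phi_0$ satisfies
\[
-\Delta\phi_0+r^2\phi_0=4\phi_0,\qquad 0\le\phi_0\le e^{3-r},\qquad\max\phi_0=1 .
\]

The function $g=e^{-r^2/2}$ solves the same equation. We compare $\phi_0$ with $g$ by the quotient argument of \cite{BCN97}. The function $q=\phi_0/g$ satisfies $\divv(g^2\nabla q)=0$ in $\R^5$. Test this equation with $q\eta^2$, where $\eta=1$ on $B_L$, $\eta$ is supported in $B_{2L}$, and $|\nabla\eta|\le2/L$. We get
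\[
\int_{B_L}g^2|\nabla q|^2\le4\int_{\R^5}\phi_0^2|\nabla\eta|^2
\le\frac{M}{L^2}\int_{\{|z|\le2L\}}e^{-2r}\,d\xi\,dz\le\frac ML .
\]
Hence $q$ is constant, and $\phi_0=g$. This proves the $\mathcal C^1_{\rm loc}$ convergence.

Since $g>0$, the quotient $|\nabla\psi|/\psi$ is therefore bounded on compact subsets of $\Pi$, uniformly for small $\e$. By \eqref{Kid},
\[
|\nabla(\gamma(\psi))|=\frac{4\Lambda\,\psi\,|\nabla\psi|}{(1+\psi^2)^3}\le4\Lambda\,\frac{|\nabla\psi|}{\psi}.
\]
So Schauder estimates apply uniformly away from the axis, and they give the $\mathcal C^2_{\rm loc}$ convergence.

\medskip
\noindent{\bf Step 3. Proof of i).}
\medskip

By Proposition~\ref{prop:reg} iii), all critical points of $\psi$ in $\Pi$ lie on $\{z=0\}$, where $\psi_{zz}<0$ and $\psi_{rz}=0$. On this line, Step 2 shows that
\[
\frac{\psi_r}{r\max\phi}=2\hat\phi+r\hat\phi_r\longrightarrow(2-r^2)e^{-r^2/2}
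\]
uniformly on $[0,3]$ and in $\mathcal C^1([1,2])$. Hence, for small $\e$, there is exactly one critical point $(r_0,0)$ with $0<r_0\le3$. It is a nondegenerate maximum.

At a critical point with $r>3$, equation \eqref{GS} gives
\[
\psi_{rr}=-\psi_{zz}+(r^2-\gamma)\psi>0 .
\]
So every such point is a strict local minimum of $\psi(\cdot,0)$. As $\psi(r,0)$ is positive and tends to zero when $r\to\infty$, it would be followed by a local maximum, which is impossible. Thus $(r_0,0)$ is the only critical point of $\psi$ in $\Pi$.

The function $\psi$ is positive in $\Pi$ and tends to zero on the axis and at infinity. Its level sets $\{\psi=t\}$, for $0<t<\max\psi$, are therefore compact regular curves. They are all diffeomorphic by the gradient flow, and for $t$ near the maximum each is a single closed curve around $(r_0,0)$. So they are nested Jordan curves. Since $B=\psi^2/2$, rotating them about the axis gives i).

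\medskip
\noindent{\bf Step 4. Proof of ii).}
\medskip

In the notation of Lemma~\ref{lem:GS},
\[
\omega=C'(\psi)\,(a\,e_r+b\,e_z)-\zeta\,e_\theta .
\]
Here $C'=\gamma/c>0$ on $[0,\infty)$, because $\mu>0$. The meridian velocity $a\,e_r+b\,e_z$ equals $2\phi\,e_z\ne0$ on the axis. Elsewhere it vanishes only on the circle $\{r=r_0,\ z=0\}$. On that circle $\zeta=(\psi_{rr}+\psi_{zz})/r_0<0$. Hence $\omega\ne0$ everywhere.

\medskip
\noindent{\bf Step 5. Proof of iii).}
\medskip

On the torus $\{\psi=t\}$, the projection of a streamline to $\Pi$ is periodic. During one period the azimuthal angle increases by
\[
\Theta(t)=\oint_{\{\psi=t\}}\frac{C(t)}{r\,|\nabla\psi|}\,ds .
\]
The streamlines on this torus are dense if $\Theta(t)/2\pi$ is irrational. They are torus knots of type $(k,l)$ if $\Theta(t)/2\pi=k/l$ in lowest terms. The function $\Theta$ is analytic on $(0,\max\psi)$, because $\psi$ and $C$ are analytic and the level curves are regular.

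Fix $L>0$. For $|z|\le L$ and small $r>0$ we have $\psi_r=r(2\phi+r\phi_r)>0$. Hence, for small $t$, the curve $\{\psi=t\}$ contains a graph $r=r_t(z)$, $|z|\le L$, and $r_t\to0$ uniformly as $t\to0$. By \eqref{vphi}, along this graph the azimuthal angle grows with $z$ at the rate
\[
\frac{c(\psi)\,\phi}{2\phi+r\phi_r}\longrightarrow\frac{\sqrt\mu}{2}\qquad\text{as }t\to0 .
\]
The integrand defining $\Theta$ is positive, so $\liminf_{t\to0}\Theta(t)\ge L\sqrt\mu$. Since $L$ is arbitrary, $\Theta(t)\to+\infty$ as $t\to0$.

Thus $\Theta/2\pi$ is a nonconstant analytic function whose range contains a half-line. It takes rational values at only countably many $t$, and it takes every sufficiently large rational value. This proves iii) and completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Abe22} K. Abe, \emph{Existence of vortex rings in Beltrami flows}, Comm. Math. Phys. 391 (2022), 873--899.

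\bibitem{Agm82} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{ASV26} D. Alonso-Or\'an, D. S\'anchez-Sim\'on del Pino and J. J. L. Vel\'azquez, \emph{Rigidity results for Euler flows in two dimensional exterior domains}, arXiv:2610.06309.

\bibitem{BCN97} H. Berestycki, L. Caffarelli and L. Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997), 69--94.

\bibitem{Bog00} O. I. Bogoyavlenskij, \emph{Astrophysical jets as exact plasma equilibria}, Phys. Rev. Lett. 84 (2000), 1914--1917.

\bibitem{CC15} D. Chae and P. Constantin, \emph{Remarks on a Liouville-type theorem for Beltrami flows}, Int. Math. Res. Not. (2015), 10012--10016.

\bibitem{CLV19} P. Constantin, J. La and V. Vicol, \emph{Remarks on a paper by Gavrilov: Grad--Shafranov equations, steady solutions of the three dimensional incompressible Euler equations with compactly supported velocities, and applications}, Geom. Funct. Anal. 29 (2019), 1773--1793.

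\bibitem{DER25} F. De Regibus, F. Esposito and D. Ruiz, \emph{Rigidity results for finite energy solutions to the stationary 2D Euler equations}, arXiv:2505.04542.

\bibitem{DEP21} M. Dom\'inguez-V\'azquez, A. Enciso and D. Peralta-Salas, \emph{Piecewise smooth stationary Euler flows with compact support via overdetermined boundary problems}, Arch. Ration. Mech. Anal. 239 (2021), 1327--1347.

\bibitem{FWXZ26} B. Fan, Y. Wang, C. Xie and W. Zhan, \emph{Rigidity of stationary and uniformly rotating planar Euler flows in the $C^1$ Yudovich class}, arXiv:2609.30664.

\bibitem{FB74} L. E. Fraenkel and M. S. Berger, \emph{A global theory of steady vortex rings in an ideal fluid}, Acta Math. 132 (1974), 13--51.

\bibitem{Gav19} A. V. Gavrilov, \emph{A steady Euler flow with compact support}, Geom. Funct. Anal. 29 (2019), 190--197.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

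\bibitem{Gru10} A. Gruzinov, \emph{Solitary magnetic bubbles}, arXiv:1006.1368.

\bibitem{HN19} F. Hamel and N. Nadirashvili, \emph{A Liouville theorem for the Euler equations in the plane}, Arch. Ration. Mech. Anal. 233 (2019), 599--642.

\bibitem{JX09} Q. Jiu and Z. Xin, \emph{Smooth approximations and exact solutions of the 3D steady axisymmetric Euler equations}, Comm. Math. Phys. 287 (2009), 323--349.

\bibitem{Mor58} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. 80 (1958), 198--218.

\bibitem{Nad14} N. Nadirashvili, \emph{Liouville theorem for Beltrami flow}, Geom. Funct. Anal. 24 (2014), 916--921.

\bibitem{Ni80} W.-M. Ni, \emph{On the existence of global vortex rings}, J. Analyse Math. 37 (1980), 208--247.

\bibitem{Pre56} K. H. Prendergast, \emph{The equilibrium of a self-gravitating incompressible fluid sphere with a magnetic field. I}, Astrophys. J. 123 (1956), 498--507.

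\bibitem{Smi15} C. B. Smiet, S. Candelaresi, A. Thompson, J. Swearngin, J. W. Dalhuisen and D. Bouwmeester, \emph{Self-organizing knotted magnetic structures in plasma}, Phys. Rev. Lett. 115 (2015), 095001.

\bibitem{Tur89} B. Turkington, \emph{Vortex rings with swirl: axisymmetric solutions of the Euler equations with nonzero helicity}, SIAM J. Math. Anal. 20 (1989), 57--73.

\end{thebibliography}

\end{document}
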